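\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\fin}{f_{\rm in}}
\newcommand{\hl}{h^{\rm lin}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Landau damping in a ball]{Nonlinear Landau damping near inhomogeneous steady states in a ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove nonlinear Landau damping, for all times, near a class of spatially inhomogeneous steady states of the Vlasov--Poisson system whose particles move on bound orbits. The theorem covers spherically symmetric solutions inside or outside a specularly reflecting sphere, with gravitational or electrostatic interaction, and symmetric solutions in a magnetic mirror. We assume that the relevant orbits meet the wall (or the midplane of the mirror) transversally and turn once between two such meetings. We also impose a spectral condition, which always holds at small amplitude.

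For sufficiently small Gevrey perturbations, the field converges at any prescribed polynomial rate to the field of a nearby steady state, and the distribution function scatters. Earlier nonlinear damping results for the Vlasov--Poisson system with bound orbits in a potential well hold for times at most of order $\epsilon^{-1}$, where $\epsilon$ is the size of the perturbation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the relaxation of a confined collisionless gas. The model case is the Vlasov--Poisson system in the unit ball of $\R^3$,
\begin{equation}\label{VP3}
\partial_tf+v\cdot\nabla_yf-\nabla_y(V+\phi)\cdot\nabla_vf=0,\qquad \Delta\phi=\iota\int f\,dv,
\end{equation}
with specular reflection on $|y|=1$. Here $V$ is a given radial potential, possibly zero, and $\iota=1$ for gravity, $\iota=-1$ for a plasma.

Phase mixing is expected to drive stable solutions of such systems to equilibrium; for stellar systems this idea goes back to Lynden-Bell \cite{LB}. It was justified at the nonlinear level by Mouhot--Villani \cite{MV} for homogeneous plasmas on the torus. In a trap or a curved container there are two further difficulties. The limiting field is a nonzero function, selected by the evolution, and it changes the orbits. Also, the Fourier transform no longer diagonalizes the Poisson equation and the free flow at the same time, so the usual analysis of plasma echoes is not available.

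We overcome both difficulties for orbits with one turning point. The strategy is adapted from the proof by Ionescu--Jia \cite{IJ} of nonlinear inviscid damping near monotonic shear flows.

\subsection{The main theorem} We consider compactly supported functions $f(t,x,w,L)$, with $0\le x<x_*$ and $w,L\in\R$, which solve
\begin{equation}\label{Vl}
\partial_tf+w\partial_xf-\big(LB'(x)+E(t,x)\big)\partial_wf=0,\qquad f(t,0,w,L)=f(t,0,-w,L),
\end{equation}
\begin{equation}\label{Po}
E=E[f]:=V'+\E[f],\qquad \E[f](x):=\int\big(\kappa_0(x)+\kappa(x)\one_{x'>x}\big)f\,dx'dw\,dL.
\end{equation}
The functions $B,\kappa_0,\kappa$ are real analytic on $[0,x_*]$, and solutions are understood to be locally Lipschitz. There are three main examples. In the first two $r=|y|$.

\emph{The ball.} For spherically symmetric solutions of \eqref{VP3} take $x=1-r$, $w=-y\cdot v/r$, $L=|y\wedge v|^2$, $B=1/(2r^2)$, $\kappa_0=0$ and $\kappa=-\iota\pi/r^2$.

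\emph{A gas around a reflecting planet.} For \eqref{VP3} in $|y|>1$, with $V=-M/r$, take $x=r-1$, $w=y\cdot v/r$, $L=-|y\wedge v|^2$, $B=-1/(2r^2)$ and $\kappa_0=-\kappa=\iota\pi/r^2$.

\emph{A magnetic mirror.} Here $x$ is arclength along the field line, $B$ is the (even) field strength, $L$ is the magnetic moment, and $\kappa=-\kappa_0=B$. There is no wall, and the condition at $x=0$ expresses the symmetry $f(t,-x,-w,L)=f(t,x,w,L)$.

For a static force $W(x)$ let
\begin{equation}\label{aP}
a(u,p,L)^2:=\frac1{2p}\int_0^1(LB'+W)(p-spu^2)\,ds,\qquad P(p,L):=\int_{-1}^1\frac{du}{a(u,p,L)}.
\end{equation}
If $a>0$ for $|u|\le1$, then the curve
\begin{equation}\label{orb}
x=p(1-u^2),\qquad w=-2pu\,a(u,p,L),\qquad -1\le u\le1,
\end{equation}
is an orbit of \eqref{Vl} with $E=W$. It leaves $x=0$, turns at $x=p$, and returns after time $P$. We call it the orbit $(p,L)$.

Let $F$ be a steady state and $W_*:=E[F]$. We make two assumptions.

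\medskip
$(A)$ There is a rectangle $\RR=[p_-,p_+]\times[L_-,L_+]$, with $0<p_-<p_+<x_*$, such that $a^2>0$ and $\partial_La^2>0$ on $[-1,1]\times\RR$ for $W=W_*$. On the orbits in $\RR$ we have $F=F(p,L)$, where $F(p_+,\cdot)=0$ and $\partial_pF$ is supported in the interior of $\RR$. In the region enclosed by the orbit $(p_-,L)$ we have $F=F(p_-,L)$, and $F=0$ elsewhere.
\medskip

For $e\in C[0,x_*]$ and $\Re\varsigma>0$ let $\mathcal M(\varsigma)e:=\E[h]$, where $h$ is the specular solution of
$$\big(\varsigma+w\partial_x-(LB'+W_*)\partial_w\big)h=e\,\partial_wF.$$
We show in subsection \ref{secK0} that $\mathcal M$ extends continuously to $\Re\varsigma\ge0$, with values in the compact operators.

\medskip
$(B)$ The number $1$ is not an eigenvalue of $\mathcal M(\varsigma)$ for any $\varsigma$ with $\Re\varsigma\ge0$.
\medskip

The admissible regularity is expressed through the constant, computed for $W=W_*$,
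\begin{equation}\label{defb}
b:=\frac18\min_{[-1,1]\times\RR}\frac{\partial_L\log a}{-\partial_L\log P}\in(0,1/8].
\end{equation}

\begin{theorem}\label{main}
There is an absolute constant $c_0>0$ with the following property. Assume $(A)$ and $(B)$, and assume that $F$ and $W_*$ are Gevrey of order $\sigma_0\in(1,1+c_0b)$. Fix a compact subset $\RR'$ of the interior of $\RR$ and numbers $x_0,\Lambda,J>0$. Then there is $\overline\epsilon>0$ such that the conclusions below hold whenever $\fin-F$ is supported on the orbits in $\RR'$,
\begin{equation}\label{data}
|\partial^\gamma_{x,w,L}(\fin-F)|\le\epsilon\,\Lambda^{|\gamma|}|\gamma|!^{\sigma_0}\quad\text{for all }\gamma,\qquad\epsilon\le\overline\epsilon,
\end{equation}
and $\fin$ satisfies the compatibility condition
\begin{equation}\label{comp}
\fin\text{ is even in }w\quad\text{and}\quad\big(w\partial_x-(LB'+E[\fin])\partial_w\big)\fin=0\qquad\text{for }x\le x_0.
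\end{equation}

(i) The system \eqref{Vl}--\eqref{Po} has a unique global solution with $f(0)=\fin$, and $f(t)-F$ is supported on the orbits in $\RR$.

(ii) There are a static force $W_\infty$, with $\|W_\infty-W_*\|_{L^\infty}\lesssim\epsilon$, and a solution $f_\infty$ of the linear equation \eqref{Vl} with $E=W_\infty$, such that
\begin{equation}\label{decay}
\|E(t)-W_\infty\|_{L^\infty}+\|f(t)-f_\infty(t)\|_{L^\infty}\lesssim\epsilon\langle t\rangle^{-J}\qquad\text{for }t\ge0.
\end{equation}

(iii) As $t\to\infty$, $f(t)$ converges weakly to a steady state $F_\infty$ with $E[F_\infty]=W_\infty$.
\end{theorem}

For $F=0$ condition $(B)$ is trivial. If also $V=0$, then in the ball $(A)$ holds for every rectangle in $(0,1)\times(0,\infty)$, and $b=1/8$. This gives an unconditional statement.

\begin{corollary}
Let $V=0$ and $\iota=\pm1$. Let $h$ be spherically symmetric, Gevrey of order less than $1+c_0/8$, and compactly supported in $\{|y|<1,\ y\wedge v\ne0\}$. For every $J$ and all sufficiently small $\epsilon$, the solution of \eqref{VP3} with data $\epsilon h$ converges weakly to a steady state, and its field converges uniformly at the rate $\epsilon\langle t\rangle^{-J}$.
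\end{corollary}

\subsection{Remarks} The following comments concern the scope of the theorem.

(1) The force $W_*$ need not be small. No separate monotonicity condition on the period is needed, since $\partial_La^2>0$ holds whenever $B'>0$ for $x>0$, and it implies $\partial_LP<0$.

(2) Condition $(B)$ is the analogue of the Penrose condition. The proof uses no other restriction on the size of $F$, but we verify $(B)$ only in a perturbative range. Choose any analytic $W_*$ and any Gevrey profile $F$ as in $(A)$, and put $V'=W_*-\E[sF]$. For $W_*=0$ this describes a neutralizing background. Since $\mathcal M$ is linear in $s$ and bounded in $\varsigma$, condition $(B)$ holds for $sF$ when $|s|$ is below a fixed threshold.

(3) The support assumptions exclude grazing orbits, where solutions can be singular \cite{Guo}. Condition \eqref{comp} prevents a singularity from starting at the corner $t=x=0$. It holds if $\fin-F$ vanishes near $x=0$ and has integral zero. If $F=0$, it suffices that $\fin$ vanishes near $x=0$.

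(4) We do not optimize the Gevrey exponent, and $\overline\epsilon$ depends on $J$.

(5) The presence of only one turning point is essential to the proof. Chaturvedi--Luk \cite{CL} ask what happens for Gevrey data on bound orbits in a Kepler potential. Theorem \ref{main} gives the answer when a reflecting sphere cuts off either the pericenters or the apocenters. The problem with both turning points is not settled here.

\subsection{Previous work and related results} For homogeneous states on the torus, the theorem of \cite{MV} was simplified and sharpened in \cite{BMM,GNR,IPWW}. Boxes with flat reflecting walls reduce to the torus by reflection. In curved domains with specular reflection global well-posedness is known, see for example \cite{HJV,CI}, but we know of no nonlinear damping theorem.

The linearized problem near inhomogeneous states has been studied for the HMF model \cite{FHR}, for BGK waves \cite{GL,BGHP,We}, and for gravitating systems \cite{HRSS}. The nonlinear results closest to ours hold for long but finite times, in finite regularity. Chaturvedi--Luk \cite{CL} treat small spherically symmetric data in a Kepler potential up to time $\epsilon^{-1}(\log\epsilon^{-1})^{-2}$. Eo \cite{Eo} studies the related problem near the Schwarzschild spacetime. Faou--Rousset--Seetohul \cite{FRS} treat inhomogeneous states of the HMF model up to times of order $\epsilon^{-1}$. They note that it is unclear whether analyticity could give longer times, because the convolution structure of the nonlinearity is lost. To our knowledge, Theorem \ref{main} is the first all-time nonlinear damping result for the Vlasov--Poisson system in which the particles are reflected by a potential barrier on bound orbits.

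\subsection{Main ideas} The proof has three ingredients.

\subsubsection{Renormalization and time-dependent radii} Coordinates adapted to the evolving field, and nonstationary phase in $L$, were used in \cite{CL}. For the Euler equation, adapted coordinates go back to \cite{BM}. We label an orbit by its turning point instead of its energy. Changing $L$ then changes the speed of a particle but not its path. Next we replace $L$ by the phase $z$ of the particle.

The time derivative at fixed $z$ acts on the field as the ordinary time derivative, and its commutator with the free flow is a damping term of size $1/t$. As a result, the Gevrey radius in time \emph{grows} like $t^b$. The radii in the other variables may shrink polynomially. This choice of coordinates plays the role of the shift along the critical layer in \cite{Jia,IJ}, which makes the generalized eigenfunctions smooth in the spectral parameter.

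\subsubsection{Frozen coefficients and the auxiliary profile} Following \cite{IJ}, we freeze the coefficients of the linear term, so that they are much smoother than the unknown, and we subtract the accumulated linear response. The remaining auxiliary profile is quadratic. As in \cite{IJ}, the subtraction costs a derivative, which is recovered through a stronger bound on the linear response. Since the limiting force is unknown, we freeze again at times $T,T^{3/2},T^{9/4},\dots$, in the spirit of the Newton scheme of \cite{MV}.

\subsubsection{Analysis of the linearized flow} The response of the orbit-averaged profile is a convolution in time. We invert it using $(B)$ and commute the Gevrey weights through the inverse, as is done with the limiting absorption principle in \cite{IJ}. The response of the oscillating part contains the echoes. For derivatives of very high order the damping makes it small. For all other orders it is negligible by nonstationary phase.

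\subsection{Organization} Section \ref{sec2} introduces the coordinates and states the main iteration proposition. Section \ref{sec3} contains the Gevrey calculus and the transport estimate. The auxiliary profile is estimated in section \ref{sec4}. The iteration proposition is proved in section \ref{sec5}, using linear estimates established in section \ref{sec6}. Theorem \ref{main} is deduced in section \ref{sec7}.

\section{The main iteration proposition}\label{sec2}

\subsection{Renormalization and the new equations} Let $W$ be uniformly close to $W_*$, and use \eqref{orb} as coordinates on the orbits in $\RR$. Set
$$q=\log p,\quad \ell(u)=\log(1-u^2),\quad\xi=\log x=q+\ell(u),\quad\alpha=1/a,\quad G=LB'(p)+W(p).$$
Note that $G=2p\,a(0,p,L)^2>0$. Differentiating \eqref{orb} and the identity $w^2/2=\int_x^p(LB'+W)$, we find that $\dot u=a$ along the orbits, and that
\begin{equation}\label{geo}
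dx\,dw\,dL=pG\alpha\,du\,dq\,dL,\qquad\partial_w=-\frac aG\big((1-u^2)\partial_u+2u\partial_q\big).
\end{equation}
Reflection identifies $u=1$ with $u=-1$. To follow a trajectory over several periods we let $u\in\R$, and extend $\alpha$, $\ell$, $1-u^2$ and the factor $2u$ with period $2$. Define
\begin{equation}\label{defz}
\tau(u,q,L):=\int_0^u\alpha\,du',\qquad z:=(t-\tau)/P.
\end{equation}
The solutions of \eqref{Vl} with $E=W$ are the functions $f_g:=g(z,q,L)$, where the \emph{profile} $g$ has period $1$ in $z$. If $g-F$ is supported in the interior of $\RR$, we extend $f_g$ outside these orbits as in $(A)$. We write $\bar g=\int_0^1g\,dz$ and $\widetilde g=g-\bar g$.

By $(A)$ we have $\partial_L\alpha<0$ and $\partial_LP<0$. Hence $\partial_Lz\approx t$ for large $t$, and we may use $(t,z,q,u)$ as coordinates, with $L=L(t,z,q,u)$. Derivatives of phase space functions refer to these coordinates from now on. Profiles, $\tau$ and $P$ are still differentiated as functions of their original arguments. Replacing $u=1$ by $u=-1$ only shifts $z$ by $1$, so $\partial_t,\partial_z,\partial_q$ are continuous across the wall. We do not estimate derivatives in $u$.

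By \eqref{geo}, we have $\partial_w=-(a/G)\big(Y+(1-u^2)\LL_0\big)$, where
\begin{equation*}
\begin{split}
&\LL_0:=\partial_u+\alpha\partial_t,\qquad Y:=2u\partial_q+\zeta\partial_z-(1-u^2)\alpha\partial_t,\\
&\zeta:=-P^{-1}\big((1-u^2)\alpha+2u(\partial_q\tau+z\partial_qP)\big).
\end{split}
\end{equation*}
Thus the equation \eqref{Vl} with $E=W+e$, for small $e$, becomes
\begin{equation}\label{Le}
\LL_ef=0,\qquad\LL_e:=\LL_0+\eta(e)Y,\qquad\eta(e):=\frac{e}{G+(1-u^2)e}.
\end{equation}
Also $Yf_g=\zeta\partial_zg+2u\partial_qg$. For $h$ supported in the interior of $\RR$,
\begin{equation}\label{Eh}
\E[h](t,\xi)=\int_{-1}^1\iint\big(\kappa_0+\kappa\one_{q+\ell(u)>\xi}\big)\,\mathfrak m\,h\,dz\,dq\,du,\qquad\mathfrak m:=pG\alpha|\partial_zL|.
\end{equation}

These coordinates have two properties on which everything rests. First, $\partial_t,\partial_q,\partial_z$ act on a field $e(t,\xi)$ as $\partial_t,\partial_\xi,0$. Conversely, $\partial_t$ and $\partial_\xi$ pass under the integral in \eqref{Eh} as $\partial_t$ and $\partial_q$, by translation in $q$. Second, differentiating $t=zP+\tau$ and using \eqref{defb}, we get for large $t$
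\begin{equation}\label{damp}
\frac{t\,\partial_t\alpha}{\alpha}=\frac{\partial_L\log\alpha}{\partial_L\log P}+O(1/t)\ge4b.
\end{equation}

\subsection{The norms and the iteration proposition} Fix $\sigma\in(\sigma_0,1+c_0b)$; we will have $\sigma\le3/2$. For a smooth function $\varphi$ and a vector of radii $\rr$, define the \emph{pointwise} quantities
\begin{equation*}
\begin{split}
&M_\gamma:=\frac{\rr^\gamma}{\gamma!\,|\gamma|!^{\sigma-1}},\qquad|\varphi|_{\rr,n}:=\sum_{|\gamma|=n}M_\gamma|\partial^\gamma\varphi|,\\
&|\varphi|_\rr:=\sum_{n\ge0}|\varphi|_{\rr,n},\qquad[\varphi]_\rr:=\sum_{n\ge1}|\varphi|_{\rr,n},\qquad|\varphi|^\pm_\rr:=\sum_{n\ge0}(1+n)^{\pm3/4}|\varphi|_{\rr,n}.
\end{split}
\end{equation*}
Superscripts $\le n$ and $>n$ denote partial sums. For large $T$ let
$$\lambda_T:=T^{b/2-1},\qquad\varrho_T:=T^{-6}.$$
For a profile $g(z,q,L)$, let $\|g\|_T$ be the supremum of $|g|_{(\varrho_T,\varrho_T,\lambda_T)}$. For a field $e(t,\xi)$, let $\|e\|_T$ be the supremum of $|e|_{(T^{b/2},\varrho_T)}$ over $t\ge T$.

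We fix an even integer $N$, larger than an absolute constant, and put $m=N/2+2$. Then we take $\ve_0$ small and $T_0$ large. \emph{Constants $C$ in exponents of $T$ are absolute.} Implicit constants may depend on $N$ and on the fixed data, but not on $T\ge T_0$ or $\ve\le\ve_0$, and $o(1)$ refers to $T\to\infty$. We translate time so that $\fin$ is prescribed at $t=T_0$. Choose $d_0>0$ such that $\RR'$ and the support of $\partial_pF$ are at distance at least $3d_0$ from $\partial\RR$.

We say that $\mathbf P(T)$ holds if there are a static force $W$, a profile $g$, and a bounded force $E^\circ(t,x)$ with the following properties. Here $f^\circ$ is the solution of the linear equation \eqref{Vl} with force $E^\circ$ and data $\fin$.
\begin{enumerate}
\item[(P1)] $E[f^\circ]=E^\circ$ for $t\le T+t_1$, for some $t_1>0$.
\item[(P2)] $E^\circ=W$ and $f^\circ=f_g$ for $t\ge2T$, and $\|E^\circ-W\|_T\le\ve T^{-N}$.
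\item[(P3)] $\|W-W_*\|_T$ and $\|\partial_q^l\partial_L^k(g-F)\|_T$, for $l\le1$ and $k\le m$, are at most $\ve(2-1/T)$.
\item[(P4)] The support of $g-F$ is at distance at least $d_0(1+1/T)$ from $\partial\RR$.
\end{enumerate}
Thus $f^\circ$ is the true solution up to time $T$, after which the field is smoothly frozen.

\begin{proposition}\label{iter}
Assume that $T\ge T_0$, $\ve\le\ve_0$, and $\mathbf P(T)$ holds. Let $T':=T^{3/2}$. Then $\mathbf P(T')$ holds, with new objects $W^\sharp,g^\sharp,E^\sharp,f^\sharp$ such that $E^\sharp=E^\circ$ for $t\le T$, and
\begin{equation}\label{incr}
|W^\sharp-W|+|g^\sharp-g|+\sup_{T\le t\le T'}\big(|E^\sharp-W|+|f^\sharp-f_g|\big)\le\ve T^{C-N}.
\end{equation}
\end{proposition}

Sections \ref{sec3}--\ref{sec6} are devoted to this proposition. In them we assume $\mathbf P(T)$ and use the coordinates attached to $W$.

\subsection{The variables of the argument} We work on $T\le t\le3T'$, with the following radii in $(t,z,q)$:
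\begin{equation}\label{radii}
\rr(t):=(\mu(t),\varrho(t),\varrho(t)),\qquad\mu(t):=T^{3b/8}(t/T)^b,\qquad\varrho(t):=T^{-7}/t.
\end{equation}
For fields the radii in $(t,\xi)$ are $(\mu,\varrho)$. At $t\approx T$ these are smaller, by a power of $T$, than the radii in $\|\cdot\|_T$. At $t\approx T'$ they are larger, by a power of $T$, than those in $\|\cdot\|_{T'}$. We write $\|\varphi\|_{\theta\rr}=\sup|\varphi|_{\theta\rr(t)}$ and $\|\varphi\|=\|\varphi\|_\rr$, and similarly with superscripts. Let $\mathcal S$ be the Banach space of fields with $\|e\|<\infty$ which vanish for $t\le T+t_1$. They are extended by zero to earlier times.

The known quantities are
$$e_0:=E^\circ-W,\qquad h_0:=f^\circ-f_g,\qquad R:=E[f^\circ]-E^\circ.$$
For small $e\in\mathcal S$, let $f^\circ+h[e]$ be the solution of \eqref{Vl} with force $E^\circ+e$. We define the linear response $\hl$, the operator $K$, and the auxiliary profile $h^*$ by
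\begin{equation}\label{hlin}
\LL_0\hl=-G^{-1}e\,Yf_g,\quad\hl|_{t=T}=0,\qquad Ke:=\E[\hl],\qquad h^*:=h[e]-\hl.
\end{equation}
Then $f^\circ+h[e]$ solves the full system \eqref{Vl}--\eqref{Po} exactly when
\begin{equation}\label{fix}
(1-K)e=R+\E[h^*].
\end{equation}

\section{Gevrey spaces and the transport estimate}\label{sec3}

\subsection{Gevrey spaces} Norms of this kind and their composition rule are classical; see \cite{MS}, and the generator functions of \cite{GNR}.

\begin{lemma}\label{jets}
(i) We have $|\varphi\psi|_\rr\le|\varphi|_\rr|\psi|_\rr$, also for the partial sums $\le n$. Moreover $|\varphi\psi|_\rr^-\le|\varphi|_\rr|\psi|^-_\rr$ and $|\varphi\psi|_\rr^+\le|\varphi|^+_\rr|\psi|^+_\rr$.

(ii) If $[\Phi_i]_\rr\le r_i'$ for all $i$, then $|\varphi\circ\Phi|_\rr\le|\varphi|_{\rr'}\circ\Phi$.

(iii) We have $|\partial_i\varphi|_{\rr,n}\le r_i^{-1}(n+1)^\sigma|\varphi|_{\rr,n+1}$. In particular $|\partial^\nu\varphi|_{\rr/2}\lesssim_\nu\rr^{-\nu}|\varphi|_\rr$.

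(iv) For a vector field $\beta$,
$$\sum_{|\gamma|\le n}M_\gamma\big|[\partial^\gamma,\beta\cdot\nabla]\varphi\big|\le\sum_{|\gamma|\le n}\sum_i\frac{\gamma_i[\beta^i]_\rr}{r_i}M_\gamma|\partial^\gamma\varphi|.$$
The estimate holds term by term, so the terms containing any given derivative of $\beta^i$ may be omitted from both sides.
\end{lemma}

\begin{proof}
Part (i) is the Leibniz rule together with $n_1!\,n_2!\le(n_1+n_2)!$. Part (ii) follows by composing Taylor series, since $k!\,n_1!\cdots n_k!\le(n_1+\dots+n_k)!$ when all $n_j\ge1$. Part (iii) is immediate. For (iv), consider the term $\binom\gamma\nu\partial^\nu\beta^i\,\partial^{\gamma'}\varphi$, where $\nu\ne0$ and $\gamma'=\gamma-\nu+e_i$. Then $|\gamma'|\le|\gamma|$ and $|\nu|!\,|\gamma'|!\le|\gamma|!$. Hence $M_\gamma\binom\gamma\nu\le M_\nu M_{\gamma'}\gamma'_i/r_i$.
\end{proof}

We call a function of $(t,z,q,u)$ \emph{slow} if
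$$|\partial_t^i\partial_z^k\partial_q^l\varphi|\le A^{n+1}n!^\sigma\,t^{-i-k}\varrho_T^{-l},\qquad n=i+k+l,$$
for some $A\lesssim1$. Slow functions form an algebra which is preserved by $t\partial_t$, $t\partial_z$ and $\varrho_T\partial_q$.

\begin{lemma}\label{slow}
(i) For $|u|\le1$ the functions $L$, $\alpha$, $G^{\pm1}$, $t\mathfrak m$ and $\varrho_T\zeta/t$ are slow. If $\varphi$ is slow and $\theta\lesssim1$, then
\begin{equation}\label{sl}
[\varphi]_{\theta\rr}\lesssim\mu/t\le T^{-b/8}\lambda_T,\qquad[\varphi]_{\theta\rr}-\theta\mu|\partial_t\varphi|=o(\theta\mu/t).
\end{equation}

(ii) For $\theta\lesssim1$ we have $\|Yf_g\|_{\theta\rr}\le T^C$. If $h$ is supported in the interior of $\RR$, then
\begin{equation}\label{basic}
\|\E[h]\|\lesssim\|h\|,\qquad\|\E[h]\|^+\lesssim\|h\|^+,\qquad\|Yh\|^-\le T^C\|h\|^+.
\end{equation}
The first bound also holds at each fixed time.

(iii) Write $\widetilde g=\sum_{k\ne0}g_k(q,L)e^{2\pi ikz}$. Let $A_k$ be the product of a fixed slow function with $g_k$, $kg_k$ or $\partial_qg_k$, evaluated at $L=L(t,z,q,u)$. Then
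\begin{equation}\label{Ak}
\sum_k\|\partial_z^jA_k\|\lesssim_j\ve T^{C-jb/2}\qquad\text{for every }j\ge0.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{aP} and (P3), the functions $\alpha,G,\tau,P$ satisfy uniform Gevrey bounds in $(q/\varrho_T,L)$. The function $L$ solves $(z/t)P+\tau/t=1$, and the $L$-derivative of the left side is bounded away from zero. By the implicit function theorem in Gevrey classes \cite{Kom}, $L$ is uniformly Gevrey in $(z/t,1/t,q/\varrho_T)$. Hence it is slow, and so are the other functions listed. The bounds \eqref{sl} follow by summation, since $\varrho/\varrho_T=1/(Tt)$ and $1\le\mu=o(t)$.

By \eqref{sl} and Lemma \ref{jets} (ii), (iii), a derivative of the profile may be composed with $L(t,z,q,u)$ at the cost of a factor $T^C$. This gives the bound on $Yf_g$. The bounds on $\E$ follow from \eqref{Eh}, because the range of $z$ has length $O(t)$. The bound on $Yh$ follows from Lemma \ref{jets} (iii) and $\sigma\le3/2$.

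For (iii), note that $\|\widetilde g\|_T\le4\ve$. Three integrations by parts in the formula for $g_k$ give summability in $k$, at the cost of $T^C$. Each derivative $\partial_z$ of $A_k$ costs either $1/t$ or $1/(t\lambda_T)\le T^{-b/2}$.
\end{proof}

\subsection{The transport estimate} For $t'<t$ let $\omega=\omega(t',t):=1+b(t-t')/t$. Then
\begin{equation}\label{om}
\omega\le(t/t')^b,\qquad\sup_n(1+n)^j\omega^{-n}\lesssim_j\big(t/(t-t')\big)^j.
\end{equation}

\begin{lemma}\label{transport}
Assume that $\|e\|\le T^{-N/3}$.

(i) Let $\LL_e\varphi=0$. Consider two points, at times $t'<t$, on a characteristic which stays in $\RR$. Then for every $n\le\infty$
\begin{equation}\label{tr1}
|\varphi(t)|^{\le n}_{\rr(t)}\le|\varphi(t')|^{\le n}_{\rr(t')/\omega}.
\end{equation}
If $e=0$, then also $|\varphi(t)|_{\omega\rr(t)}\le|\varphi(t')|_{\rr(t')}$.

(ii) Let $\LL_eh=S$, where $h$ and $S$ vanish near $t=T$ and $S$ is supported at distance at least $d_0/2$ from $\partial\RR$. Then
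\begin{equation}\label{tr2}
\|h\|\lesssim T'\|S\|^-,\qquad\text{and}\qquad\|h\|^+\lesssim T'\|S\|\quad\text{if }e=0.
\end{equation}
Along the characteristics $L$ is constant and $q$ moves by at most $T^C\|e\|$.
\end{lemma}

\begin{proof}
Write $\LL_e=\partial_u+\beta\cdot\nabla_{t,z,q}$, where $\beta=(\alpha,0,0)+\widetilde\beta$ and $\|\widetilde\beta\|\le T^C\|e\|$. The coefficients are bounded and measurable in $u$, and smooth in $(t,z,q)$. So the flow is smooth in $(t,z,q)$, and the last assertion of the lemma is clear.

Choose $b'\in[0,b]$ with $(t/t')^{b'}=\omega$. Let $\theta(s)=(s/t)^{b'}$ or, if $e=0$, let $\theta(s)=(s/t')^{b'}$. Apply $\partial^\gamma$ to the equation, and keep the term $\gamma_t(\partial_t\alpha)\partial^\gamma\varphi$ with its sign. The other commutator terms are bounded by Lemma \ref{jets} (iv) and \eqref{sl}. We also differentiate the weights $M_\gamma$, formed with the radii $\theta(s)\rr(s)$, where $s$ is the time along the characteristic. Using \eqref{damp}, we obtain for finite $n$
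\begin{equation}\label{ode}
\begin{split}
\frac{d}{du}|\varphi|^{\le n}_{\theta\rr}\le\frac\alpha s\sum_{|\gamma|\le n}M_\gamma|\partial^\gamma\varphi|\Big\{&\gamma_t\big(b+b'-4b+o(1)\big)\\
&+(\gamma_z+\gamma_q)\big(b'-1+o(1)\big)\Big\}\le0.
\end{split}
\end{equation}
This proves (i).

For (ii) write $h=\int_{u'<u}\varphi_{u'}\,du'$, where $\varphi_{u'}$ solves the homogeneous equation and equals $S$ at $u=u'$. Along a characteristic $t-t'\approx u-u'$. By (i) and \eqref{om}, both bounds reduce to $\int_0^{T'}(T'/d)^{3/4}\,dd\lesssim T'$.
\end{proof}

\section{Control of the auxiliary profile}\label{sec4}

We begin with the known quantities.

\begin{lemma}\label{source}
We have $R\in\mathcal S$ and
$$\|h_0\|_{2\rr}+\|R\|\le\ve T^{C-N},\qquad\sup_{t\ge2T}|\partial_tR|_{\rr/2}\le\ve T^{-2N}.$$
\end{lemma}

\begin{proof}
The function $h_0$ vanishes for $t\ge2T$ and solves $\LL_{e_0}h_0=-\eta(e_0)Yf_g$. We integrate backward in time, with radii $\theta(t)\rr(t)$, where $\theta(t)=2(t/T)^A$. By (P2), the field $e_0$ is bounded by $\ve T^{-N}$ at these radii. Repeat the computation \eqref{ode} with $u$ decreasing, now using $|t\partial_t\alpha|\lesssim1$. The brace becomes at most $|\gamma|(O(1)-A)$, which is nonpositive for a large constant $A$. Duhamel's formula gives the bound on $h_0$. Its support is within $T^{C-N}$ of the support of $\nabla_{z,q}g$.

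Next we write
$$R=R_s+\E[f_{\widetilde g}]+\E[h_0]-e_0,\qquad R_s:=E[f_{\bar g}]-W,$$
where $R_s$ does not depend on $t$. In the formula \eqref{Eh} for $\E[f_{\widetilde g}]$, derivatives in $t$ and $q$ do not act on the factors $e^{2\pi ikz}$. Integrating by parts in $z$ and using \eqref{Ak}, we get $\|\E[f_{\widetilde g}]\|\le\ve T^{-3N}$. Since $R(T)=0$ by (P1), it follows that $|R_s|_{\varrho(T)}\le\ve T^{C-N}$. As $\varrho$ is decreasing, this proves the bound on $R$. For $t\ge2T$ we have $\partial_tR=\partial_t\E[f_{\widetilde g}]$, which gives the last bound.
\end{proof}

\begin{proposition}\label{aux}
If $e\in\mathcal S$ and $\|e\|\le T^{-N/2}$, then
\begin{equation}\label{quad}
\|\hl\|^++\|h[e]\|\le T^C\|e\|,\qquad\|h^*\|\le T^C\big(\|e\|+\ve T^{-N}\big)\|e\|.
\end{equation}
\end{proposition}

\begin{proof}
The bound on $\hl$ follows from \eqref{hlin} and the second estimate in \eqref{tr2}. Let $\delta\eta:=\eta(e_0+e)-\eta(e_0)$. By \eqref{Le} we have $\LL_{e_0+e}h[e]=-\delta\eta\,Y(f_g+h_0)$. Therefore
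$$\LL_{e_0+e}h^*=-(\delta\eta-e/G)\,Yf_g-\delta\eta\,Yh_0-\eta(e_0+e)\,Y\hl.$$
Expanding $\eta$ in a geometric series gives $\|\delta\eta\|\lesssim\|e\|$ and $\|\delta\eta-e/G\|\lesssim(\|e_0\|+\|e\|)\|e\|$. The first two terms on the right are then bounded by Lemmas \ref{slow} and \ref{source}. The third term loses a derivative, but \eqref{basic} gives
$$\|\eta(e_0+e)Y\hl\|^-\le T^C(\|e_0\|+\|e\|)\|\hl\|^+.$$
The first estimate in \eqref{tr2} now gives the bound on $h^*$, and hence the bound on $h[e]$.
\end{proof}

\section{Control of the full field: proof of Proposition \ref{iter}}\label{sec5}

Write $K=K_0+K_1$, where $K_0$ and $K_1$ are defined by \eqref{hlin} with $g$ replaced by $\bar g$ and $\widetilde g$ respectively. The operator $K_0$ commutes with $\partial_t$. Let
$$\varpi(t):=\big(1+T^{-1/4}(t-2T)_+\big)^{N/2}.$$
The following linear estimates are proved in the next section.

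\begin{proposition}\label{lin}
The operator $1-K$ is invertible on $\mathcal S$. For $e\in\mathcal S$,
\begin{equation}\label{lin1}
\|e\|\lesssim\|(1-K)e\|,\qquad\|K_1e\|_{\rr/2}\lesssim T^{-N}\|e\|.
\end{equation}
Moreover, if $e$ vanishes near $t=T$ and $\|e\|_{\rr/4}<\infty$, then
\begin{equation}\label{lin2}
\sup\varpi|e|_{\rr/4}\lesssim\sup\varpi|(1-K_0)e|_{\rr/4}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{iter}] {\bf Step 1.} We solve \eqref{fix}. Let $\Phi(e):=(1-K)^{-1}(R+\E[h^*])$. By Lemma \ref{source}, \eqref{quad} and \eqref{lin1}, the map $\Phi$ preserves the ball $\|e\|\le\ve T^{C-N}$ in $\mathcal S$, for a suitable $C$.

For $e_1,e_2$ in this ball, $h[e_1]-h[e_2]$ solves \eqref{Vl} with the source $(e_1-e_2)\partial_w(f^\circ+h[e_2])$, and the last factor is bounded. The operator $K$ is likewise of Volterra type in the supremum norm. Hence, with a constant depending on $T$,
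$$\sup_{t'\le t}\|(\Phi(e_1)-\Phi(e_2))(t')\|_{L^\infty}\le C_T\int_T^t\sup_{t'\le s}\|(e_1-e_2)(t')\|_{L^\infty}\,ds.$$
So the iterates $\Phi^j(0)$ converge uniformly. Their limit $e$ lies in the ball, by the Arzel\`a--Ascoli theorem and Fatou's lemma, and it solves \eqref{fix}. The function $f^\circ+h[e]$ is Lipschitz, since its $u$-derivative is given by \eqref{Le}.

{\bf Step 2.} We show that $e$ is almost constant at the end of the interval. We have
$$(1-K_0)\partial_te=\partial_tR+\partial_t\mathcal N,\qquad\mathcal N:=K_1e+\E[h^*],\qquad\|\mathcal N\|_{\rr/2}\le\ve T^{C-2N}.$$
Note that $\varpi=1$ for $t\le2T$, and $\varpi\approx T^{5N/8}$ on $[T',3T']$. By \eqref{lin2} and Lemma \ref{source},
$$\sup\varpi|\partial_te|_{\rr/4}\le\ve T^{C-N}+\ve T^{C-2N+5N/8}.$$
Thus $|\partial_te|_{\rr/4}\le\ve T^{C-13N/8}$ on $[T',3T']$. On this interval $\mu\approx T^{7b/8}$ and $\varrho\approx T^{-17/2}$, while $(T')^{b/2}=T^{3b/4}$ and $\varrho_{T'}=T^{-9}$. Integrating in time, we obtain
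\begin{equation}\label{flat}
|e(t)-e(T')|_{((T')^{b/2},\varrho_{T'})}\le\ve T^{C-13N/8}=o\big(\ve(T')^{-N}\big),\qquad T'\le t\le3T'.
\end{equation}

{\bf Step 3.} We freeze the field. Fix a cutoff $\chi$, Gevrey of order $\sigma_0$, with $\chi(s)=0$ for $s\le4/3$ and $\chi(s)=1$ for $s\ge5/3$. Define
$$\widehat e:=\big(1-\chi(t/T')\big)e+\chi(t/T')e(T'),\qquad E^\sharp:=E^\circ+\widehat e,\qquad W^\sharp:=W+e(T').$$
Then $\|\widehat e\|\lesssim\|e\|$. For $t\le3T'$ we have $f^\sharp=f^\circ+h[\widehat e\,]$, and $\|h[\widehat e\,]\|\le\ve T^{C-N}$ by \eqref{quad}.

Property (P1) holds at $T'$, because $\widehat e=e$ for $t\le4T'/3$. For $t\ge2T'$ the force is $W^\sharp$, so $f^\sharp$ has a profile $g^\sharp$ in the coordinates attached to $W^\sharp$. The bound in (P2) follows from \eqref{flat}. The bound for $W^\sharp$ in (P3) holds because the radii decrease and $T^{C-N}\le1/T-1/T'$.

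{\bf Step 4.} We estimate $g^\sharp$ from the trace of $f^\sharp$ at $u=-1$. Denote the new coordinates by $(z',q',L)$, and the new period by $P^\sharp$. By periodicity, it suffices to work near points where
$$t=(z'-1/2)P^\sharp(q',L)\in[2T',3T'].$$
Let $(z,q)$ be the old coordinates of the same point on the wall. Then
\begin{equation}\label{gsharp}
g^\sharp(z',q',L)=g(z,q,L)+h[\widehat e\,](t,z,q,-1),\qquad z-z'=(z'-1/2)\Big(\frac{P^\sharp(q',L)}{P(q,L)}-1\Big).
\end{equation}
Equating the two expressions for $w^2/2$ shows that $y=q-q'$ solves
$$y\int_0^1(pG)(q'+sy,L)\,ds=p'\int_0^1(W^\sharp-W)(sp')\,ds,\qquad p'=\exp q'.$$
Let $\rr':=2(\varrho_{T'},\varrho_{T'},\lambda_{T'})$. The right side is at most $\ve T^{C-N}$ in $|\cdot|_{\rr'}$. The integral on the left is bounded below. By Lemma \ref{jets} (ii), (iii), as a function of $y$ it is Lipschitz with constant $T^C$ on the ball $\sup|y|_{\rr'}\le\varrho_{T'}$. The contraction principle gives $|y|_{\rr'}\le\ve T^{C-N}$. By \eqref{aP} and the same lemma, $P^\sharp(q',L)-P(q,L)$ obeys a bound of the same form. Hence so does $z-z'$.

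It follows that $[z]_{\rr'}+[q]_{\rr'}\lesssim\varrho_{T'}=o(\varrho(t))$, and that
$$[t]_{\rr'}\lesssim T'\big(\lambda_{T'}+\varrho_{T'}/\varrho_T\big)\lesssim T^{3b/4}=o(\mu(t)).$$
We apply Lemma \ref{jets} (ii) to the last term in the formula for $g^\sharp$, and to the mean value formula for $g(z,q,L)-g(z',q',L)$. This gives $|g^\sharp-g|_{\rr'}\le\ve T^{C-N}$. For $l\le1$ and $k\le m$, Lemma \ref{jets} (iii) then yields
$$\|\partial_q^l\partial_L^k(g^\sharp-g)\|_{T'}\le\ve T^{C-N+3m/2}=\ve T^{C+3-N/4}\le\ve(1/T-1/T').$$
This proves (P3). The supports move by at most $T^{C-N}$, which proves (P4). The bounds \eqref{incr} have been obtained along the way.
\end{proof}

\section{Analysis of the linearized operator: proof of Proposition \ref{lin}}\label{sec6}

\subsection{The representation formula and the high orders} In the original variables the source in \eqref{hlin} is $e\,\partial_wf_g$. So $\int\hl=0$, and $\kappa_0$ does not contribute to $K$. Integrating along the free flow, we find
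\begin{equation}\label{rep}
Ke=-\kappa\int_{-1}^1\int_{-\infty}^u\iint\one_{q+\ell(u)>\xi}\frac{\mathfrak m}{G}\,(Yf_g)(u')\,e\big(t-\Delta,q+\ell(u')\big)\,dz\,dq\,du'\,du,
\end{equation}
where $\Delta:=\tau(u)-\tau(u')$. Only $d:=u-u'\lesssim t$ contributes. The function $\Delta/d$ is an average of values of $\alpha$, so it is slow, and $\Delta\approx d$.

By Duhamel's formula and \eqref{tr1},
$$\sup_\xi|Ke(t)|_\rr\le T^C\int_T^t\sup_{t'\le s,\,\xi}|e(t')|_\rr\,ds.$$
Hence the Neumann series for $(1-K)^{-1}$ converges in $\mathcal S$. Our task is to bound its norm uniformly.

By \eqref{basic} and \eqref{tr2}, each of $K,K_0,K_1$ is bounded from $\|\cdot\|$ to $\|\cdot\|^+$ with norm at most $T^C$. So there is an absolute constant $C_1\ge1$ such that, with $n_1:=T^{C_1}$,
\begin{equation}\label{high}
\|Ke\|^{>n_1}+\|K_1e\|^{>n_1}\le\tfrac14\|e\|.
\end{equation}
We now fix the constant in Theorem \ref{main} as $c_0:=1/(8C_1)$. Then
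\begin{equation}\label{n1}
n_1^{\sigma-1}\le T^{b/8}.
\end{equation}

\subsection{The oscillating part} The next lemma disposes of the echoes.

\begin{lemma}\label{echo}
For $e\in\mathcal S$ we have $\|K_1e\|^{\le n_1}\le T^{-N}\|e\|$.
\end{lemma}

\begin{proof}
Fix $u,u'$ in \eqref{rep}, and expand $\widetilde g$ in a Fourier series. Up to a factor $T^C$, the integral in $z$ is a sum of terms
\begin{equation}\label{osc}
\sum_{k\ne0}\int e^{2\pi ikz}A_k\,\mathsf e\,dz,\qquad\mathsf e:=e\big(t-\Delta,q+\ell(u')\big).
\end{equation}
Here $A_k$ is as in Lemma \ref{slow} (iii), and is compactly supported in $z$. Since $\Delta/d$ is slow, for every $j$ we have
$$\partial_z^j\mathsf e=\sum_{i\le j}c_{ij}\,(\partial_t^ie)\big(t-\Delta,q+\ell(u')\big),\qquad|c_{ij}|_\rr\lesssim_jd^{\,i}t^{-j}.$$
As a function of $(t,z,q,u)$, each factor $(\partial_t^ie)(t-\Delta,q+\ell(u'))$ is annihilated by $\LL_0$. By \eqref{tr1}, Lemma \ref{jets} (iii) and \eqref{om}, its norm $|\cdot|_\rr^{\le n_1}$ is at most
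$$\sup_{n\le n_1}\omega^{-n}\Big(\frac{(n+i)^\sigma}{\mu(T)}\Big)^i\|e\|\lesssim_i\Big(\frac{n_1^{\sigma-1}}{\mu(T)}\cdot\frac td\Big)^i\|e\|.$$
The powers of $d$ cancel. Since $\mu(T)=T^{3b/8}$, the bound \eqref{n1} gives
$$|\partial_z^j\mathsf e|_\rr^{\le n_1}\lesssim_jT^{-jb/4}\|e\|.$$
We integrate by parts $j$ times in \eqref{osc}, then differentiate in $(t,q)$ under the integral, and use \eqref{Ak}. The remaining integrations cost a factor $T^C$. So $\|K_1e\|^{\le n_1}\lesssim_jT^{C-jb/4}\|e\|$, and it suffices to take $j$ large.
\end{proof}

\subsection{The averaged part}\label{secK0} Let $\mathcal C$ be the space of bounded continuous functions on $(0,x_*]$.

\begin{lemma}\label{kernel}
We have $K_0e(t)=\int_0^\infty\KK(\Delta)e(t-\Delta)\,d\Delta$, where $\KK(\Delta)$ acts on $\mathcal C$ by
\begin{equation}\label{Kdef}
\KK(\Delta)e(\xi)=-2\kappa\int_{-1}^1\int_{-1}^1\int\one_{q+\ell(u)>\xi}\;v\,\mathsf k(\Delta,q;u,v)\,e(q+\ell(v))\,dq\,dv\,du.
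\end{equation}
For some $c\approx1$ the scalar kernel satisfies, uniformly in $(q,u,v)$ and with derivatives taken in $(\Delta,q)$,
\begin{equation}\label{kb}
\int_0^\infty\langle\Delta\rangle^{N/2}\,|\mathsf k|_{(c\lambda_T\Delta,\,c\lambda_T\varrho_T)}\,d\Delta\lesssim1.
\end{equation}
If $\KK_*$ is the kernel for $(W,\bar g)=(W_*,F)$, then $\int\|\KK-\KK_*\|\,d\Delta\to0$ as $\ve\to0$, uniformly in $T$.
\end{lemma}

\begin{proof}
{\bf Step 1.} We have $Yf_{\bar g}=2u\,\partial_q\bar g$. In \eqref{rep} we return to the variable $L$, and write $u'=v-2k$ with $v\in[-1,1]$ and $k\in\Z$. This gives \eqref{Kdef} with the kernel $\sum_k\mathsf k_k$, summed over $v-2k<u$. Here $\mathsf k_k\,d\Delta$ is the image of the measure $\mathfrak a\,dL$ under the map $L\mapsto\Delta_k$, where
$$\mathfrak a:=p\,\alpha(u)\,\partial_q\bar g,\qquad\Delta_k:=\tau(u)-\tau(v)+kP.$$

With $d=u-v+2k$, the function $\Delta_k/d$ is uniformly Gevrey in $(q/\varrho_T,L)$, and $-\partial_L\Delta_k\approx\Delta_k\approx d$. Hence the inverse function $L$ is uniformly Gevrey in $(\Delta/d,q/\varrho_T)$. For small $c$ it satisfies $[L]\le\lambda_T$ at the radii in \eqref{kb}. By Lemma \ref{jets} (ii) and (P3), the function $\mathsf k_k=\mathfrak a/|\partial_L\Delta_k|$ is $O(1/d)$ in this norm, and it is supported where $\Delta\approx d$. This proves \eqref{kb} on any bounded range of $\Delta$, since boundedly many $k$ contribute there.

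{\bf Step 2.} Let $\Delta\ge\Delta_0$, with $\Delta_0$ a large constant. For real $\nu$, define $L(\nu,\Delta,q)$ by $\tau(u)-\tau(v)+\nu P=\Delta$, and put
$$\mathfrak h(\nu):=\frac{\mathfrak a}{|\partial_L(\tau(u)-\tau(v))+\nu\,\partial_LP|}.$$
This is a smooth function supported where $\nu\approx\Delta$, and $\sum_k\mathsf k_k=\sum_{k\in\Z}\mathfrak h(k)$. As in Lemma \ref{slow}, the function $L$ is slow, with $(\Delta,\nu)$ in place of $(t,z)$. Using the $m$ additional derivatives in (P3), we see that $\partial_\nu^m\mathfrak h$ is $O(\Delta^{-1-m})$ in the norm of \eqref{kb}. The Poisson summation formula then gives, in the same norm,
$$\sum_{k\in\Z}\mathfrak h(k)=\int\mathfrak h\,d\nu+O(\Delta^{-m}),\qquad\int\mathfrak h\,d\nu=\int\frac{\mathfrak a}{P}\,dL.$$
The main term does not depend on $v$. It therefore contributes nothing to \eqref{Kdef}, because $v\,e(q+\ell(v))$ is odd in $v$. So we may take
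$$\mathsf k:=\sum_k\mathsf k_k-\chi(\Delta/\Delta_0)\int\frac{\mathfrak a}{P}\,dL.$$
Since $m=N/2+2$, the bound \eqref{kb} follows.

{\bf Step 3.} By \eqref{kb}, large $\Delta$ contribute little to $\int\|\KK-\KK_*\|\,d\Delta$, uniformly in $T$ and $\ve$. The same is true of the pairs $(u,u')$ with small $d$, since they have small measure and $\int|\mathsf k_k|\,d\Delta\lesssim1$. On the remaining set the kernels converge uniformly as $\ve\to0$. Indeed, by (P3), $\mathfrak a$ converges uniformly and is equicontinuous in $L$, and $\Delta_k$ converges in $C^1$ as a function of $L$.
\end{proof}

The map $\Delta\mapsto\KK_*(\Delta)$ is norm continuous on $(0,\infty)$ and integrable. Its Laplace transform is $\mathcal M(\varsigma)$, which thus extends continuously to $\Re\varsigma\ge0$. By \eqref{Kdef} and \eqref{kb}, $\mathcal M(\varsigma)$ maps the unit ball of $\mathcal C$ to a bounded equicontinuous subset of $C[0,x_*]$. So it is compact, and $(B)$ implies that $1-\mathcal M(\varsigma)$ is invertible on $\mathcal C$.

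We use the operator-valued Paley--Wiener theorem, see \cite{Gr} or \cite[Theorem 0.7]{Pr}. It states that if $\KK_*$ is a Bochner integrable function on $\R_+$ with values in the bounded operators on a Banach space, and $1-\widehat{\KK_*}(\varsigma)$ is invertible for all $\Re\varsigma\ge0$, then there is an integrable $\mathcal G$ with $\mathcal G=\KK_*+\KK_**\mathcal G=\KK_*+\mathcal G*\KK_*$. By the last assertion of Lemma \ref{kernel} and a Neumann series, for $\ve_0$ small we obtain
\begin{equation}\label{PW}
\sup_{t'\le t,\,\xi}|\varphi|\lesssim\sup_{t'\le t,\,\xi}|(1-K_0)\varphi|
\end{equation}
for all bounded continuous $\varphi$ which vanish for times at most $T$.

\begin{lemma}\label{inv}
Let $\theta\le1$, let $n$ be finite, and let $\pi=1$ or $\pi=\varpi$. If $e$ has bounded derivatives and vanishes near $t=T$, then, uniformly in $n$,
$$\sup\pi|e|_{\theta\rr}^{\le n}\lesssim\sup\pi|(1-K_0)e|^{\le n}_{\theta\rr}.$$
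\end{lemma}

\begin{proof}
For $\gamma=(i,l)$ let $D^\gamma:=t^i\partial_t^i\partial_\xi^l$. Then $|e|_{\theta\rr}=\sum\widetilde M_\gamma(t)|D^\gamma e|$, where $\widetilde M_\gamma(t)$ are the weights with radii $(\theta\mu(t)/t,\theta\varrho(t))$. These weights do not increase in $t$.

Differentiating the identity $(\mathsf k*e)(st)=\int s\,\mathsf k(s\Delta)\,e(s(t-\Delta))\,d\Delta$ at $s=1$ gives
$$t^i\partial_t^i(\mathsf k*e)=\sum_{j\le i}\binom ij\big(\Delta^{j-1}\partial_\Delta^j(\Delta\mathsf k)\big)*\big(t^{i-j}\partial_t^{i-j}e\big).$$
In \eqref{Kdef}, the derivative $\partial_\xi$ either acts on $\kappa$ or passes under the integral as $\partial_q$. So every term of $[D^\gamma,K_0]e$ has at least one derivative on $\kappa$ or on $\Delta\mathsf k$.

The radii $(\Delta\mu/t,\varrho)$ are smaller than those in \eqref{kb} by a factor $O(T^{-b/8})$. Moreover,
$$1\le\frac{\pi(t)}{\pi(t-\Delta)}\le1+O\big(T^{-1/4}\langle\Delta\rangle^{N/2}\big).$$
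Let $\mathcal A:=\sup\pi|e|_{\theta\rr}^{\le n}$. By the Leibniz rule, \eqref{kb}, and the monotonicity of the weights,
$$\sum_{|\gamma|\le n}\widetilde M_\gamma(t)\big|[\pi D^\gamma,K_0]e(t',\xi)\big|\lesssim T^{-b/8}\mathcal A\qquad\text{for }t'\le t.$$

Now fix $(t,\xi)$, and apply \eqref{PW} to $\varphi=\sum_{|\gamma|\le n}\pm\widetilde M_\gamma(t)\,\pi D^\gamma e$. The coefficients $\widetilde M_\gamma(t)$ are constants here, and the signs are chosen so that all terms are nonnegative at $(t,\xi)$. Using the monotonicity of the weights again, we get
$$\mathcal A\lesssim\sup\pi|(1-K_0)e|^{\le n}_{\theta\rr}+T^{-b/8}\mathcal A.$$
The last term can be absorbed.
\end{proof}

\subsection{Proof of Proposition \ref{lin}} Let $S=(1-K)e$. Then $(1-K_0)e=S+K_1e$. Lemmas \ref{inv} and \ref{echo} control the low orders, and \eqref{high} controls the high orders:
$$\|e\|^{\le n_1}\lesssim\|S\|+T^{-N}\|e\|,\qquad\|e\|^{>n_1}\le\|S\|+\tfrac14\|e\|.$$
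Adding these gives the first bound in \eqref{lin1}. The second follows from Lemma \ref{echo} and $\|K_1e\|_{\rr/2}^{>n_1}\le2^{-n_1}\|e\|$. Finally, \eqref{lin2} follows from Lemma \ref{inv} by letting $n\to\infty$. \qed

\section{Proof of the main theorem}\label{sec7}

{\bf Step 1.} We construct the solution on a short interval $[T_0,T_0+t_0]$. In Steps 1 and 2 constants may depend on $T_0$, and Gevrey norms have order $\sigma_0$ unless stated otherwise. Let $W:=E[\fin]$, which is within $O(\epsilon)$ of $W_*$ in a Gevrey norm. The difference $k=f-\fin$ should solve
\begin{equation}\label{loc}
\partial_tk+w\partial_xk-(LB'+W+\E[k])\partial_wk=\E[k]\,\partial_w\fin-\Sigma,
\end{equation}
where $\Sigma:=(w\partial_x-(LB'+W)\partial_w)\fin$. The function $\Sigma$ is $O(\epsilon)$ in a Gevrey norm. By \eqref{comp}, it has integral zero and is supported in $x\ge x_0$.

We iterate, starting from $k^0=0$, and define $k^{j+1}$ by \eqref{loc} with $\E[k^j]$ in place of $\E[k]$. Let $A$ exceed the speeds on the supports. If $k^j$ has integral zero and is supported in $x\ge x_0-A(t-T_0)$, then $\E[k^j]$ vanishes to the left of this set. So $k^{j+1}$ has the same two properties, and for small $t_0$ the wall plays no role.

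Use Lemma \ref{jets} (iv) in the variables $(x,w,L)$, with equal radii which decrease linearly in time at a large rate. It gives $\sup|k^{j+1}|_\rr\lesssim t_0(\epsilon+\sup|k^j|_\rr)$ as long as $\sup|k^j|_\rr\le1$. Thus the iterates are $O(\epsilon)$ for small $t_0$. They converge uniformly, as in Step 1 of section \ref{sec5}.

Time derivatives are estimated from \eqref{loc}. For small $\lambda$ and $\delta$, let
$$\mathcal A_i:=\sum_{i'\le i}\sum_\nu\frac{\delta^{i'}\lambda^{|\nu|}}{(i'+|\nu|)!^{\sigma_0}}\sup|\partial_t^{i'}\partial^\nu_{x,w,L}k|.$$
The Leibniz rule gives $\mathcal A_{i+1}-\mathcal A_0\lesssim\delta(1+\mathcal A_i)(\mathcal A_i/\lambda+\epsilon)$. For $\delta\ll\lambda$ it follows by induction that $\mathcal A_i\lesssim\epsilon$ for all $i$. So $k$ is $O(\epsilon)$ in a Gevrey norm in all the variables.

{\bf Step 2.} We verify $\mathbf P(T_0)$. Let
$$E^\circ:=W+\big(1-\chi(2(t-T_0)/t_0)\big)\E[k].$$
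Then (P1) holds, and $E^\circ=W$ for $t\ge T_0+t_0$. By the estimates of Step 1, $f^\circ(T_0+t_0)-\fin$ is $O(\epsilon)$ in a Gevrey norm and vanishes near $x=0$. By \eqref{comp}, in the coordinates attached to $W$ the function $f^\circ(T_0+t_0)$ is independent of $u$ near $u=\pm1$, with the same value at both ends. It therefore defines a periodic Gevrey profile $g$.

The coordinates attached to $W$ and to $W_*$ differ by $O(\epsilon)$ in a Gevrey norm. Hence $g-F$ is $O(\epsilon)$ in a Gevrey norm, and (P4) holds for small $\epsilon$. Since $\sigma_0<\sigma$, a Gevrey bound of order $\sigma_0$ controls the norms of order $\sigma$ with any fixed radii. So (P2) and (P3) hold with $\ve=C(T_0)\epsilon$, and $\ve\le\ve_0$ if $\overline\epsilon$ is small.

{\bf Step 3.} We apply Proposition \ref{iter} with $T_{j+1}=T_j^{3/2}$. This produces a global solution $f$, forces $W_j$ and profiles $g_j$. The support property in (i) follows from (P3), (P4) and Lemma \ref{transport}. If $f_1,f_2$ are two solutions, the specular condition gives
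$$\frac d{dt}\|f_1-f_2\|_{L^2}\le\|\E[f_1-f_2]\|_{L^\infty}\|\partial_wf_2\|_{L^2},$$
and uniqueness follows from Gr\"onwall's inequality.

By \eqref{incr}, the sequences $W_j$ and $g_j$ converge uniformly to limits $W_\infty$ and $g_\infty$, with errors at most $\ve T_j^{C-N}$. Let $f_\infty$ be the free solution with force $W_\infty$ and profile $g_\infty$. For $t\le T_{j+1}$, formulas \eqref{aP}, \eqref{orb} and \eqref{defz} show that the coordinates $(z,q)$ attached to $W_j$ and to $W_\infty$ differ by at most $T_j^C\|W_j-W_\infty\|_{L^\infty}$. The profile $g_j$ has Lipschitz constant at most $T_j^C$. Together with \eqref{incr}, this gives for $T_j\le t\le T_{j+1}$
$$\|E(t)-W_\infty\|_{L^\infty}+\|f(t)-f_\infty(t)\|_{L^\infty}\le\ve T_j^{C-N}\le\ve\,t^{-2(N-C)/3}.$$
Choosing $N\ge C+3J/2$ and undoing the translation in time, we obtain \eqref{decay}.

{\bf Step 4.} The profile $g_\infty$ is continuous, and $\partial_Lz\approx t$. Approximating $\widetilde g_\infty$ by smooth trigonometric polynomials in $z$ and integrating by parts in $L$, we see that $f_{\widetilde g_\infty}$ tends weakly to zero. Hence $f(t)$ converges weakly to $F_\infty:=f_{\bar g_\infty}$, which is stationary for the force $W_\infty$. Passing to the limit in \eqref{Po} gives $E[F_\infty]=W_\infty$. This proves (iii) and completes the proof. \qed

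\end{document}
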